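\documentclass{amsproc}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newenvironment{notation}{\medskip\noindent{\bf Notation\ }}{\medskip}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\bp}{\mathbf{p}}
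\newcommand{\p}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}

\begin{document}

\title[Blow-up for Schr\"odinger flows]{Rational curves and finite time blow-up for Schr\"odinger flows into K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Schr\"odinger flow from $\RR^n$, $n\ge2$, into a compact K\"ahler manifold $N$ has smooth solutions which blow up in finite time, provided that $N$ contains a rational curve satisfying a nondegeneracy condition. The metric of $N$ is arbitrary. The result applies to every uniruled projective manifold, and to manifolds of Calabi-Yau and of general type containing an infinitesimally rigid immersed rational curve.
\end{abstract}

\maketitle

\section{Introduction}

Let $N$ be a compact connected K\"ahler manifold of complex dimension $k$, with complex structure $J$ and Levi-Civita connection $\nabla$. Let $M$ be $\RR^n$ or a closed Riemannian $n$-manifold. A map $u:M\to N$ has energy and tension
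\[
E(u)=\frac12\int_M|du|^2,\qquad \tau(u)=\operatorname{Tr}\nabla du .
\]
The Schr\"odinger flow is the Hamiltonian flow of $E$,
\begin{equation}\label{flow}
\p_tu=J(u)\tau(u).
\end{equation}
The spaces $H^s(M,N)$ are defined by embedding $N$ in a Euclidean space, as in \cite{KLPST}. For large $s$, equation (\ref{flow}) is locally well posed in $H^s$ for every target \cite{DW,McG,KLPST}. This paper is about whether these local solutions can cease to exist. Ding \cite[\S4]{D} predicted that they can when $n\ge2$. We show that rational curves, that is nonconstant holomorphic maps $\CP^1\to N$, produce such singularities.

\begin{defn}\label{regular}
A rational curve $f$ is \emph{nondegenerate} if the holomorphic maps $\CP^1\to N$ near $f$ form a complex manifold $\cM$ with $T_g\cM=H^0(g^*TN)$. It is \emph{regular} if, in addition, there are integers $d_1=2$ and $d_2,\dots,d_k\le1$ such that
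\[
g^*TN\cong\cO(d_1)\oplus\dots\oplus\cO(d_k)\qquad\mbox{for all }g\in\cM .
\]
\end{defn}

These conditions involve only the complex structure. The next statement is classical, and its proof is recalled in Appendix A.

\begin{proposition}\label{exist}
$N$ contains a regular rational curve in each of the following cases.
\begin{enumerate}
\item $N$ is projective and uniruled.
\item $N$ contains an immersed rational curve whose normal bundle is a sum of negative line bundles.
\item $N$ is projective, and some rational curve of least area in $N$ is nondegenerate. The regular curve can then be taken of least area.
\end{enumerate}
\end{proposition}

The first case includes all Fano manifolds, and in particular every metric on $S^2$. The second includes all non-minimal surfaces, K3 surfaces containing a smooth rational curve, the general quintic threefold, and the Fermat surfaces of general type. Thus the target may be K\"ahler-Einstein with Einstein constant of any sign.

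The singular set $\Sigma$, and a complex coordinate $z$ transverse to it, are chosen in one of two ways.
\begin{itemize}
\item[(a)] $M$ is $\RR^2$ or any closed surface, and $\Sigma$ is a point. Then $z$ is an isothermal coordinate centered at $\Sigma$, with conformal factor $1$ at $\Sigma$.
\item[(b)] $n\ge3$, and $M$ is $\RR^n$ or a closed manifold containing a flat ball. Then $\Sigma=\{|x'|=R_0,\ x_n=0\}$ is a round $(n-2)$-sphere in that ball, and
\[
z=|x'|-R_0+i\big(x_n+(n-2)t/R_0\big).
\]
\end{itemize}
Our main result is the following.

\begin{theorem}\label{main}
Let $f$ be a regular rational curve in $N$. Let $u^\circ:M\to N$ be smooth, constant outside a compact set, and equal to $f(\infty)$ near $\Sigma$. For every $\epsilon>0$ there are a solution $u$ of (\ref{flow}), lying in $C([-T,0),H^s(M,N))$ for all $s$, and a continuous map $u_*$ with $\|u_*-u^\circ\|_{H^1}<\epsilon$, such that the following hold as $t\uparrow0$.
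\begin{enumerate}
\item Outside any neighborhood of $\Sigma$, $u(t)\to u_*$ in every $H^s$.
\item Let $\la(t)=|t|/\log^2|t|$. In the variable $\xi=z/\la(t)$, $u(t)$ converges locally smoothly to a translate of $f$. Moreover $\la(t)\|du(t)\|_{L^\infty}\to\|df\|_{L^\infty(\CC)}$.
\item The measures $\frac12|du(t)|^2$ converge weakly to $\frac12|du_*|^2+E(f)\,\mathrm{vol}_\Sigma$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Suppose that $N$ contains a regular rational curve $f$, and let $M$ be as in (a) or (b).
\begin{enumerate}
\item If $n=2$, there are smooth data of energy arbitrarily close to $E(f)$ whose solutions blow up in finite time.
\item If $n\ge3$, every smooth map which is constant outside a compact set is an $H^1$ limit of smooth data whose solutions blow up in finite time.
\end{enumerate}
\end{corollary}

For $n=1$ smooth solutions are global \cite{RRS,WZ}, so the range of dimensions is optimal. On $\RR^n$, $n\ge2$, solutions which are small in the critical Sobolev space are global. This is due to Bejenaru, Ionescu, Kenig and Tataru \cite{BIKT1} for $S^2$ and to Li \cite{Li} for general $N$. In dimension two the natural candidate for the threshold of global regularity is the least energy of a harmonic sphere; see \cite{BIKT2} for equivariant maps into $S^2$. Corollary \ref{cor} shows that the threshold cannot exceed $E(f)$.

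To our knowledge, the published examples of blow-up from smooth finite energy data are all $1$-equivariant maps from $\RR^2$ to the round sphere. The first were found by Merle, Rapha\"el and Rodnianski \cite{MRR}, with the rate that appears in Theorem \ref{main}. Perelman \cite{P} obtained a continuum of rates, and Jendrej, Xu, Yuan and Zhao \cite{JXYZ} recently obtained a quantized family. For the same target, equivariance was removed by D\'avila, del Pino and Wei \cite{DPW} for the harmonic map heat flow, and by Wei, Zhang and Zhou \cite{WZZ} for the Landau-Lifshitz-Gilbert equation. Both papers need dissipation. Blow-up along a circle, the model for case (b), was constructed in \cite{R} for the nonlinear Schr\"odinger equation and in \cite{DPPW} for the heat flow.

We first build a map which solves (\ref{flow}) up to an error $O(|t|^\infty)$. The alternation of elliptic corrections near the bubble with dispersive ones away from it goes back to Krieger, Schlag and Tataru \cite{KST}; see \cite{Ka} for a version in conormal spaces. A nonlocal equation for the scale, of the kind found in Section 4, appears in \cite{DPW}. For a general target there are three further difficulties.
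\begin{itemize}
\item The summands $\cO(1)$ of $f^*TN$ are resonances, which force the curve to deform as it shrinks.
\item The negative summands prevent the bubble from following the background, and create logarithmic tails.
\item No gauge or spectral theory adapted to the bubble is available.
\end{itemize}
One scalar operator, inverted in Section 3, takes care of the first two. For the third we observe that the growth of the linearized flow is governed not by $|du|^2$ but by the complex tensor
\begin{equation}\label{Q}
Q(u)=\sum_j\p_ju\otimes_\CC\p_ju ,
\end{equation}
where the sum runs over an orthonormal frame of $M$. This tensor vanishes on holomorphic curves, and on our approximate solution it is $O(1/|t|)$, although $|du|^2\sim\la^{-2}$. The energy method then loses only a power of $|t|$, and an exact solution is obtained by solving backward from the blow-up time, as in \cite{M}. Summing infinitely many corrections to obtain $C^\infty$ data is also done in \cite{SWZ}.

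\begin{rem}
The theorem says nothing about targets in which no rational curve is regular, nor about the stability of the blow-up.
\end{rem}

\begin{notation}
Implicit constants in $\lesssim$ may depend on $M$, $N$, $f$ and the number of derivatives taken. The letter $\e$ stands for an arbitrarily small positive number. We write $i$ for $J$. In Sections 2--4, $\langle\cdot,\cdot\rangle$ is the Hermitian metric, linear in its first argument. We fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$.
\end{notation}

\section{Geometric preliminaries}

\subsection{The equation near $\Sigma$}
For a map of $z=x+iy$ put $\p u=\frac12(u_x-iu_y)$ and $\db u=\frac12(u_x+iu_y)$, and define $\nabla_z,\nabla_{\bar z}$ likewise. The Euclidean tension is $4\nabla_z\db u$. For maps which depend only on $(t,z)$, equation (\ref{flow}) becomes
\begin{equation}\label{model}
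\cN(u):=\p_tu-4i\kappa\nabla_z\db u-A\,\p u-B\,\db u=0,\qquad \kappa(0)=1,\quad A(0)=0,
\end{equation}
with $\kappa,A,B$ smooth functions of $z$. In case (a), $1/\kappa$ is the conformal factor and $A=B=0$. In case (b), $\kappa=1$ and $A,B=i(n-2)\big((R_0+x)^{-1}\mp R_0^{-1}\big)$.

Fix holomorphic normal coordinates centered at $f(\infty)$. In them the Christoffel symbols satisfy $\Gamma(0)=0$, and
\begin{equation}\label{chart}
4\nabla_z\db u=\Delta u+4\Gamma(u)(\p u,\db u).
\end{equation}
Embed $N$ smoothly, not isometrically, in some $\RR^K\supset\CC^k$, so that near $f(\infty)=0$ the embedding is given by these coordinates. Let $\Pi$ be the nearest point projection onto $N$, and $P_q=d\Pi(q)$. Near the origin $\Pi$ is the linear projection $P_0$ onto $\CC^k$.

\subsection{Deformations of $f$}
Let $\xi$ be the affine coordinate of $\CP^1$. After a translation of $\xi$ we may assume that $\int\langle\xi f',f'\rangle\,d\xi=0$. For $g\in\cM$ write
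\[
g(\xi)=g(\infty)+e(g)/\xi+O(\xi^{-2}).
\]
Since $df$ maps $\cO(2)$ isomorphically onto the first summand of $f^*TN$, we have $e_0=e(f)\ne0$. Let $H_g$ be the space of holomorphic sections of $g^*TN$ which vanish at $\infty$. Define
\[
V=de(H_f),\qquad V_+=\{Y(\infty):Y\in H^0(f^*TN)\},\qquad V_-=V_+^\perp ,
\]
with orthogonal projections $\pi_V,\pi_\pm$.

The map $g\mapsto g(\infty)$ has constant rank, so its image is a submanifold $N_+$ with $T_0N_+=V_+$. By reparametrization, $g(\xi)\in N_+$ for large $\xi$. Hence $e(g)\in V_+$ whenever $g(\infty)=0$.

The only holomorphic sections which vanish to second order at $\infty$ are the multiples of $g'$. Therefore $(p,v)=(\pi_+g(\infty),\pi_Ve(g))$ is a submersion to $V_+\times V$ whose fibers are orbits of the translations. So $\cM$ has holomorphic coordinates $(p,v,\alpha)$, near $(0,e_0,0)$, in which
\[
g=h_{p,v}(\cdot-\alpha),\qquad h_{0,e_0}=f,\qquad h_{p,\mu v}=h_{p,v}(\cdot/\mu).
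\]
The last property is arranged by choosing $h$ first for $v$ in a hyperplane through $e_0$. We have
\[
e(h_{0,v})=v+\fn(v),\qquad \fn(v)\in V_+\cap V^\perp,\qquad \fn(e_0)=0,\quad d\fn(e_0)=0,
\]
and $\fn$ extends to a cone around $e_0$ as a function homogeneous of degree one.

For $y\in V$ define $\Theta(v)y\in\CC$ by requiring that
\[
Y_y=\p_vh[y]-(\Theta(v)y)\,h'
\]
be $L^2(\CC)$-orthogonal to $h'$ when $p=0$. Then $\Theta(e_0)e_0=0$ by our normalization. The sections $g'$ and $Y_y(\cdot-\alpha)$ span $H_g$. For $p=0$ we have $Y_y=(y+d\fn(v)y)/\xi+O(\xi^{-2})$.

\subsection{The Jacobi operator}
The linearization of the tension at a holomorphic map $g$ is
\[
\cJ\varphi=4\nabla_\xi\nabla_{\bar\xi}(P_g\varphi).
\]
A function $F$ on $\CC$ has \emph{order $s$} if $|\nabla^lF|\lesssim\langle\xi\rangle^{s-l}$ for all $l$. It has order $s+$ if it has order $s+\e$ for all $\e>0$. We write $\cZ F$ for the angular mean of $\pi_-P_0F$.

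\begin{lemma}\label{jacobi}
Let $g\in\cM$, and assume in (b) and (c) that $g(\infty)=0$.
\begin{itemize}
\item[(a)] If a section $F$ of order $-2+$ is $L^2$-orthogonal to $H_g$, then $\cJ\varphi=F$ has a solution of order $0+$.
\item[(b)] For $y\in V_-$ there is a solution $G_y$ of $\cJ G_y=0$ which, for large $\xi$, equals $y\log|\xi|^2+\Upsilon y$ plus a term of order $-1+$. Here $\Upsilon\in\operatorname{End}V_-$.
\item[(c)] If in (a) the function $\cZ F$ has order $-3+$, then $\varphi$ can be chosen so that $\cZ\varphi$ is a constant plus a term of order $-1+$.
\end{itemize}
The solutions are linear in the data, depend smoothly on $g$, and obey the corresponding estimates.
\end{lemma}

\begin{proof}
We use a standard property of the Cauchy transform, with Taylor terms of the kernel removed when $s>0$. Let $s\notin\ZZ$, and let $F$ be a scalar function of order $s-1$ with $\int\xi^lF=0$ for all integers $0\le l<-s-1$. Then $\db\varphi=F$ has a solution of order $s$, given by an operator which depends only on the integer part of $s$.

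Since the splitting type is constant, Grauert's theorem gives holomorphic frames $Y_1,\dots,Y_k$ over $\CC$, depending holomorphically on $g$, such that the $\xi^{d_j}Y_j$ form a frame at $\infty$. The sections $\xi^lY_j$ with $0\le l<d_j$ span $H_g$.

(a) The equation $4\nabla_\xi\psi=F$ is equivalent to $4\p\langle\psi,Y_j\rangle=\langle F,Y_j\rangle$. We solve it with $\langle\psi,Y_j\rangle$ of order $\e-1-d_j$. The moment conditions needed for this say exactly that $F\perp H_g$. Thus $\psi$ has order $-1+$.

Let $H'$ be the space of sections $\psi'$ for which each $\langle\psi',Y_j\rangle$ is a polynomial in $\bar\xi$ of degree at most $-d_j-2$. These sections have order $-2$ and satisfy $\nabla_\xi\psi'=0$, so we may arrange that $\psi\perp H'$. Write $\psi=\sum\psi^jY_j$. The condition $\psi\perp H'$ is the moment condition for solving $\db\varphi^j=\psi^j$ with $\varphi^j$ of order $\e+d_j$. Put $\varphi=\sum\varphi^jY_j$.

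(b) Define $\psi$ by $\langle\psi,Y_j\rangle=c_j\bar\xi^{-d_j-1}$ for $d_j<0$, and $\langle\psi,Y_j\rangle=0$ for $d_j\ge0$. Then $\nabla_\xi\psi=0$, and for suitable $c_j$ we have $\psi=y/\bar\xi+O(|\xi|^{-2})$. Make $\psi$ orthogonal to $H'$ and solve $\nabla_{\bar\xi}G=\psi$ as in (a). In the chart, $\db(G-y\log|\xi|^2)$ has order $-2$. So $G-y\log|\xi|^2$ is a constant plus a term of order $-1+$. The $V_+$ component of the constant is removed by subtracting a holomorphic section.

(c) In the chart $\cJ=\Delta+4\Gamma(g)(g',\db\,\cdot)$, and $\Gamma(g)g'$ has order $-3$. Hence the radial function $\Delta\cZ\varphi$ has order $-3+$, and $\cZ\varphi=y\log|\xi|^2+y'$ plus a term of order $-1+$. Subtract $G_y$.
\end{proof}

\section{Analytic preliminaries}

\subsection{Symbols}
We work near $(t,z)=(0,0)$ in $\{t\le0\}$, and shrink the neighborhood freely. Fix $\eta=1/10$ and $\delta=1/20$, and set
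\[
\ell=\log\frac1{|t|},\quad \la=\frac{|t|}{\ell^2},\quad \rho^2=|t|^{1+\eta},\quad \xi=\frac z\la,\quad r^2=|t|+|z|^2,\quad \sigma=\la+|z| .
\]
We modify $\la$ away from $t=0$ so that it is positive, and constant for $t\le-1/10$. We write $D=t\p_t$ and $\cS=\p_t-i\Delta$. We use the cutoffs
\[
\chi_0=\chi(|z|^2/|t|),\qquad \chi_\rho=\chi(|z|^2/\rho^2),\qquad \om=1-\chi(|\xi|^2/\xi_0^2).
\]
The constant $\xi_0\ge1$ is so large that $g(\xi)$ lies in the chart for $|\xi|\ge\xi_0$ and all $g$ near $f$. The region $|\xi|\le2\xi_0$ is called the \emph{core}.

\begin{defn}
$S^{a,b}$ is the class of functions, smooth on $\{t\le0\}$ away from the origin, such that
\[
|\p_t^j\nabla^lF|\lesssim r^{a-2j-\e}\sigma^{b-l}\qquad\mbox{for all }j,\ l\mbox{ and }\e>0 .
\]
$S^a$ is the class of functions of $t$ alone with $|D^jq|\lesssim|t|^{a/2-\e}$ for all $j$ and $\e>0$.
\end{defn}

Exponents add under multiplication. Since $r^{2+\e}\lesssim\sigma\lesssim r$, we have
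\begin{equation}\label{incl}
S^{a,b}\subset S^{a+c,b-c},\qquad S^{a,b}\subset S^{a-2c,b+c}\qquad(c\ge0).
\end{equation}
On the core the class depends only on $a+2b$. Where $|z|^2\ge|t|/2$ it depends only on $a+b$. If $F(\xi)$ has order $s+$, then $\chi_0F\in S^{-2s,s}$.

\subsection{The linear Schr\"odinger equation}

\begin{lemma}\label{outer}
Let $a>0$, $a\notin\ZZ$, and $F\in S^{a,-1}$. Then $\cS w=F$ has a solution $w=\chi_0q+\phi$, where $q=w(\cdot,0)\in S^{a+1}$ and $\phi\in S^{a,1}$.
\end{lemma}

\begin{proof}
First let $F$ be supported in $\{1/2\le r\le2\}$, with $|\p_t^j\nabla^lF|\lesssim(\epsilon+|z|)^{-1-l}$ for some $\epsilon\in[0,1]$. Let $w$ be the solution which vanishes for $t\le-4$. All bounds below are uniform in $\epsilon$.

Each $\p_t^jF$ is bounded in $L^{3/2}\subset H^{-1}$. Hence each $\p_t^jw$ is bounded in $H^{-1}$. We now use the elliptic equations
\[
i\Delta\p_t^jw=\p_t^{j+1}w-\p_t^jF .
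\]
They show first that every $\p_t^jw$ is bounded in $H^1$. They then give bounds in $W^{2,2-\e}_{loc}$, hence in $C^{1-\e}_{loc}$. Interior estimates on discs of radius $(\epsilon+|z|)/2$ yield, by induction on $l$,
\begin{equation}\label{unit}
|\p_t^jw(t,0)|\lesssim1,\qquad |\p_t^j\nabla^l(w-w(t,0))|\lesssim(\epsilon+|z|)^{1-\e-l}\qquad(|z|\le2).
\end{equation}
The same equations show that $w$ is smooth, with bounds, on $\{r\le1/3\}$. Finally $(1-\chi(|z|^2))w$ solves the Schr\"odinger equation with a smooth compactly supported source. So it is a Schwartz function of $z$, uniformly for $-4\le t\le0$, and so are its time derivatives.

In general, decompose $F$ dyadically in $r$:
\[
F=\sum_j2^{-j(a-1)}F_j(4^jt,2^jz).
\]
Each $F_j$ is of the above form, with $\epsilon=2^j\la(-4^{-j})$ and constants $O(2^{\e j})$. Let $w_j$ be the corresponding solution, and let $\mathcal T_j$ be its Taylor polynomial at the origin of parabolic degree less than $a+1$. Then $\cS\mathcal T_j=0$, because $F_j$ vanishes near the origin. Put
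\[
w=\sum_j2^{-j(a+1)}(w_j-\mathcal T_j)(4^jt,2^jz).
\]
The terms with $2^jr\sim1$ are controlled by (\ref{unit}). The terms with $2^jr\ll1$ are $O(2^{-j(a+1-\e)}(2^jr)^{[a]+2})$, and those with $2^jr\gg1$ are $O(2^{-j(a+1-\e)}(2^jr)^{[a]+1})$. These two bounds persist under $r\nabla$ and $r^2\p_t$, and they sum to $O(r^{a+1-\e})$.
\end{proof}

We also need solutions with a pole. A \emph{weight} is a function
\[
\fw=|t|^\nu\ell^{-\theta},\qquad \nu\ge0,
\]
where either $\nu\notin\ZZ$ and $\theta=0$, or $\nu\in\ZZ$ and $\theta>1$. Put $m=[\nu]$. For $\gamma$ supported in $[-1/10,0)$ let $[\gamma]_j=\sup|D^j\gamma|/\fw$. The notation $\gamma=\cO(\fw)$ means that $|D^j\gamma|\lesssim\fw$ for every $j$. For such $\gamma$, with values in $\CC^k$, put $\beta(t)=-\int_t^0\gamma$ and
\[
W_\gamma=\frac\beta z+\int_{-\infty}^0\gamma(s)\Big\{1_{s<t}\,\frac{e^{i|z|^2/4(t-s)}-1}{z}-\mathcal T\Big\}ds,\qquad \phi_\gamma=W_\gamma-\chi_0\frac\beta z .
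\]
Here $\mathcal T$ is the Taylor polynomial at $(t,z)=(0,0)$, of parabolic degree $2m+1$, of the preceding fraction. Define
\[
\cH\phi=\frac{4i}{\pi\rho^2}\int\chi'(|z|^2/\rho^2)\,\db P_0\phi\,dz,\qquad \Lambda\gamma=\cH\phi_\gamma,\qquad L\gamma=\gamma\log\frac{\rho^2}{\la^2}+\Lambda\gamma .
\]
These objects depend on the weight only through $m$.

\begin{lemma}\label{pole}
Let $\gamma=\cO(\fw)$ and $a=2\nu$. Then $\cS W_\gamma=0$ for $z\neq0$, and $\om\phi_\gamma\in S^{a,1}$. There is a constant $c_0$ such that, for $\la\le|z|\le|t|^{1/2}$,
\begin{equation}\label{expand}
\phi_\gamma=\frac i4\,\bar z\,\big(L\gamma-\gamma\log|\xi|^2+c_0\gamma+S^{a+2\eta}\big)+S^{a-2,3}.
\end{equation}
\end{lemma}

\begin{proof}
We have $e^{it\Delta}z^{-1}=z^{-1}(1-e^{i|z|^2/4t})$, which gives the equation. Decompose $\beta$ dyadically in time. After rescaling, a piece $\beta_j$ contributes $\chi(|z|^2)\beta_j/z+w_j-\mathcal T_j$. Here $w_j$ is as in the previous proof with $\epsilon=0$, and $\mathcal T_j$ is its Taylor polynomial of degree $2m+1$.

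Each $w_j$ is $\bar z$ times a radial function, so it vanishes at $z=0$ and only odd degrees occur. The prefactors are $2^{-j(a+1)}j^{-\theta}$, and $2m+1\le a+1<2m+3$. So the sum converges as before; when $\nu=m$ this uses $\theta>1$. We obtain the estimates of $S^{a,1}$ for $\phi_\gamma$, with $\sigma^{1-l}$ replaced by $|z|^{1-\e-l}$.

For $|z|^2\le|t|$ we have $i\Delta\phi_\gamma=\gamma/z+\p_t\phi_\gamma$. This is an ordinary differential equation in $|z|$. Integrating it from $0$ gives
\[
\phi_\gamma=\frac i4\bar z\big(h(t)-\gamma\log|z|^2\big)+S^{a-2,3}
\]
for some function $h$. Applying $\cH$ gives $\Lambda\gamma=h-\gamma\log\rho^2-c_0\gamma+S^{a+2\eta}$, and (\ref{expand}) follows.
\end{proof}

\subsection{The operator $L$}

\begin{lemma}\label{Lambda}
Let $\vartheta=0$ if $\theta=0$, and $\vartheta=1/(\theta-1)$ otherwise. As $t\to0$,
\begin{equation}\label{Lbound}
|D^j\Lambda\gamma|\le(\eta+\vartheta+o(1))\,\ell\,\fw\,[\gamma]_j+C_j\,\fw\max_{l<j}[\gamma]_l ,
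\end{equation}
where $o(1)$ is independent of $j$ and $\gamma$. Moreover $L\dot\la=\cO(\ell^{-2}\log\ell)$, where $m=0$.
\end{lemma}

\begin{proof}
Let $\mathsf k(x)=-\int\chi'(y)e^{iy/4x}dy$. Then $|\mathsf k|\le1$, $\mathsf k$ vanishes rapidly at $0$, and $\mathsf k$ is a smooth function of $1/x$ equal to $1$ at $x=\infty$. Put $\epsilon=|t|^\eta$. Inserting the definition of $W_\gamma$ in $\cH$ and substituting $s=tx$, we find
\[
\Lambda\gamma(t)=\int_0^\infty\gamma(tx)\,\mathcal K(x,\epsilon)\,dx,
\]
where
\[
\mathcal K=1_{x>1}\frac{\mathsf k((x-1)/\epsilon)}{x-1}-\sum_{j+l\le m}c_{jl}\frac{\epsilon^l}{x^{1+j+l}} .
\]
Here $c_{j0}=1$, and the sum is the expansion of the first term at $x=\infty$.

Suppose $|\gamma|\le\fw$. For $x>2$ we have $\mathcal K=O(x^{-m-2})$, which contributes $O(\fw)$. The first term of $\mathcal K$ on $1<x<2$ contributes at most $(\eta\ell+O(1))\fw$. The sum on $x<2$ contributes $O(\fw)$ if $\nu>m$. If $\nu=m$, we must add
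\[
(1+O(\epsilon))\int_0^1x^{-1-m}\fw(tx)\,dx=(1+O(\epsilon))\,\vartheta\ell\,\fw .
\]
This proves (\ref{Lbound}) for $j=0$. The commutators of $D$ with $\Lambda$ have kernels $(\eta\epsilon\p_\epsilon)^j\mathcal K$, $j\ge1$. For these the same splitting gives $O(\fw)$, and (\ref{Lbound}) follows.

Finally $\dot\la=-\ell^{-2}+\cO(\ell^{-3})$. The computation above gives $\Lambda\dot\la=-\eta\ell^{-1}+\ell^{-1}+O(\ell^{-2})$, while $\log(\rho^2/\la^2)=(1-\eta)\ell+4\log\ell$. So the terms of size $\ell^{-1}$ in $L\dot\la$ cancel. Since $D\dot\la=\cO(\ell^{-3})$, the derivatives of $L\dot\la$ are $O(\ell^{-2})$.
\end{proof}

\begin{lemma}\label{fixed}
Let $\theta=0$ or $\theta\ge5/2$. For small $t_1$, let $\cR(\gamma)$ be defined for $\gamma=\cO(\fw)$ supported in $[-2t_1,0)$ with $[\gamma]_0\le1$. Assume that on this interval
\[
|D^j\cR(\gamma)|\le\ell^{3/4}\fw\,\big(C[\gamma]_j+C_j\big).
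\]
Here $C$ and $C_0$ are independent of $j$, $t_1$ and $\gamma$, and $C_j$ depends on $\gamma$ only through bounds for $[\gamma]_l$, $l<j$. Assume also that $\cR$ is continuous for $C^\infty_{loc}$ convergence on sets where each $[\gamma]_j$ is bounded. Then $L\gamma+\cR(\gamma)=0$ holds near $t=0$ for some $\gamma=\cO(\fw)$.
\end{lemma}

\begin{proof}
Let $\mathcal F\gamma=-\chi(|t|/t_1)\,(\Lambda\gamma+\cR(\gamma))/\log(\rho^2/\la^2)$. We have $(\eta+2/3)/(1-\eta)<7/8$. So for one small $t_1$, independent of $j$,
\[
[\mathcal F\gamma]_0\le1,\qquad [\mathcal F\gamma]_j\le\tfrac78[\gamma]_j+C'_j,
\]
with $C_j'$ depending only on bounds for the lower norms. Choosing $M_0=1,M_1,M_2,\dots$ successively, we get an invariant set $\{[\gamma]_j\le M_j\mbox{ for all }j\}$. It is convex and compact in $C^\infty(-\infty,0)$. The map $\mathcal F$ is continuous on it by dominated convergence. Apply the Schauder-Tychonoff theorem.
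\end{proof}

All the maps $\cR$ below are built from $\Lambda$, integration in $t$ and smooth functions, so their continuity also follows from dominated convergence.

\section{The approximate solution}

\subsection{The ansatz}
A \emph{configuration} is a quadruple $\bp=(p,v,\alpha,\phi)$ of the following kind. The functions $(v,\alpha)(t)$ stay near $(e_0,0)$ and have bounded $D$-derivatives, $p\in S^1$ takes values in $V_+$, and $\phi\in S^{0,1}$ takes values in $\RR^K$. With it we associate
\begin{gather*}
g_t=h_{p,v}(\cdot-\alpha),\qquad U=\chi_0\,g_t(\xi),\qquad u=\Pi(U+\phi),\\
b=\la v,\qquad c=\la\alpha,\qquad \beta=b+\fn(b),\qquad W=\chi_0(p+\beta/z)+P_0\phi .
\end{gather*}
The map $U$ takes values in $N$, because $g_t(\xi)$ lies in the chart wherever $\chi_0\neq1$. We write $\cN$ for $\cN(u)$. For $|z|^2\le|t|$ we write $\cJ=4\nabla_z\nabla_{\bar z}P_U$, which is $\la^{-2}$ times the operator of Lemma \ref{jacobi}. In that region
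\begin{equation}\label{Ut}
\la\,\p_tU=Y_{\dot b}+(\Theta(v)\dot b-\dot c)\,h'+\la\,\p_ph[\dot p],
\end{equation}
evaluated at $\xi-\alpha$.

A change of configuration has \emph{order $a$} if $v$ and $\alpha$ change by elements of $S^a$, $p$ by an element of $S^{a+1}$, and $\phi$ by an element of $S^{a,1}$. An expression in $\bp$ has \emph{type} $S^{j,l}$ if it always lies in $S^{j,l}$, and if a change of order $a$ alters it by an element of $S^{j+a,l}$. Type $S^j$ is defined in the same way. Types multiply, and they behave in the obvious way under differentiation and under composition with smooth functions. For example, $U$ has type $S^{2,-1}$ and $\p_tU$ has type $S^{0,-1}$.

\begin{lemma}\label{structure}
\begin{itemize}
\item[(a)] $\cN=\om\,\cS W+\mbox{type }S^{2,-2}$. In particular $\cN$ has type $S^{0,-1}$.
\item[(b)] For $|z|^2\le|t|$, $\cN=\p_tU+P_U\p_t\phi-i\cJ\phi+\mbox{type }S^{0,0}$.
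\item[(c)] Let $\psi\in S^{a+2,0}$, $a\ge0$, be added to $\phi$. Modulo $S^{a+2,-1}$, $\cN$ changes by $P_U\p_t\psi-i\cJ\psi$ for $|z|^2\le|t|$, and by $\cS P_0\psi$ for $|z|^2\ge|t|/2$.
\end{itemize}
\end{lemma}

\begin{proof}
For (b), expand (\ref{model}) in $\phi$, using $\db U=0$. Each spatial derivative costs at most $\sigma^{-1}$. So the terms of the tension which are at least quadratic in $\phi$ have type $S^{0,0}$. The same holds for $\db u$, and for the product of $\phi$ or $\kappa-1$ with any term of type $S^{0,-1}$. The term $A\,\p u$ has type $S^{2,-1}\subset S^{0,0}$.

On the core (a) follows from (b), since there $S^{0,-1}=S^{2,-2}$. Outside the core we use (\ref{chart}) and write
\[
u=W+\chi_0\big(g_t(\xi)-p-\beta/z\big).
\]
The bracket is holomorphic in $z$ and has type $S^{4,-2}$. So $\cS$ maps the last term to type $S^{2,-2}$. Moreover $\p u$, $\db u$ and $\Delta u$ have types $S^{2,-2}$, $S^{0,0}$ and $S^{0,-1}$ respectively. Hence $\cN-\cS u$ has type $S^{2,-2}$.

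For (c), replace one factor $\phi\in S^{0,1}$ by $\psi\in S^{a+2,0}$ in each of the remainders above.
\end{proof}

We also note that for $\CC^k$-valued $\psi\in S^{j,l}$ and $|z|^2\le|t|$,
\begin{equation}\label{compare}
P_U\p_t(\om\psi)-i\cJ(\om\psi)=\om\,\cS\psi+S^{j+2,l-3}.
\end{equation}
Indeed, the difference consists of $-4i\om\Gamma(U)(\p U,\db\psi)$ and of terms supported in the core.

\subsection{The modulation equations}
The obstructions to applying Lemma \ref{jacobi} are the \emph{moments}
\[
\mu(Y)=\frac1\la\int\chi_\rho\,\langle P_U\cN,Y(\xi)\rangle\,dz,\qquad Y\in H_{g_t}.
\]
Define $\mu_V\in V$ by $\pi\langle\mu_V,y\rangle=\mu(Y_y(\cdot-\alpha))$, and put $\mu_c=\mu(g_t')/\|h_{0,v}'\|_{L^2}^2$. If $\cN\in S^{a,-1}$, the moments lie in $S^a$.

\begin{lemma}\label{moments}
There is a smooth function $K(v)\in\operatorname{End}V$ such that, modulo terms of type $S^\eta$,
\begin{align*}
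\mu_V&=(\pi_V+d\fn(v)^*)\Big(\dot\beta\log\frac{\rho^2}{\la^2}+\cH\phi\Big)+K(v)\dot b,\\
\mu_c&=\Theta(v)\dot b-\dot c .
\end{align*}
\end{lemma}

\begin{proof}
We use Lemma \ref{structure}(b) and $|Y|\lesssim\la/\sigma$. The remainder in that lemma contributes type $S^1$, and $\p_t\phi$ contributes type $S^{2\eta}$. In (\ref{Ut}), the last term contributes $O(\rho|\dot p|)$, which has type $S^\eta$. Setting $p=0$ in the other terms costs type $S^1$.

The remaining part of $\p_tU$ gives integrals in $\xi$, cut off at $|\xi|\sim\rho/\la$. Those involving $h'$ converge, with error $O(\la/\rho)$. They produce the formula for $\mu_c$ and do not contribute to $\mu_V$. Put $\hat y=y+d\fn(v)y$. Since $\dot\beta=\dot b+d\fn(v)\dot b$, we have $\langle Y_{\dot b},Y_y\rangle=\langle\dot\beta,\hat y\rangle|\xi|^{-2}+O(|\xi|^{-3})$. Its integral is
\[
\pi\langle\dot\beta,\hat y\rangle\log(\rho^2/\la^2)+\pi\langle K(v)\dot b,y\rangle+O(\la/\rho),
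\]
and this defines $K$.

Because $Y$ is holomorphic, an integration by parts gives
\[
-\frac i\la\int\chi_\rho\langle\cJ\phi,Y\rangle=\frac{4i}\la\int\p\chi_\rho\,\langle\db P_0\phi,Y\rangle .
\]
On the support of $\p\chi_\rho$ we may replace the metric by the Euclidean one, $Y_y$ by $\la\hat y/z$, and $g_t'$ by $0$. The error has type $S^{1-\eta}$. For $Y=Y_y$ the result is $\pi\langle\cH\phi,\hat y\rangle$.
\end{proof}

\subsection{Three corrections}

\begin{lemma}\label{moves}
Let $\bp$ be a configuration.
\begin{itemize}
\item[(I)] Suppose that $a\geq 0$, $\cN\in S^{a+2,-2}$, and the moments lie in $S^{a+\delta}$. After adding an element of $S^{a+2,0}$ to $\phi$, we have $\cN\in S^{a,0}+S^{a+2+\delta,-2}$.
\item[(O)] Let $a>0$, $a\notin\ZZ$, and let $F\in S^{a,-1}$ be $\CC^k$-valued. There is a change of order $a$ which alters $\cN$ by $-\om F-\cS(\chi_0q)+S^{a+2,-2}$. Here $q\in S^{a+1}$ is $V_-$-valued, and $q=0$ if $\cZ F=0$.
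\item[(G)] Let $q=\cO(\fw)$ be $V_-$-valued. Assume that either $\fw=|t|^{1+a/2}$ with $a>0$ and $a\notin\ZZ$, or $a=0$ and $\fw=|t|\ell^{-4}$. There is $\psi\in S^{a+2,0}$ whose addition to $\phi$ alters $\cN$ by $\cS(\chi_0q)+S^{a+2+\eta,-2}$.
\end{itemize}
\end{lemma}

\begin{proof}
(I) Let $F=\chi_0P_U\cN$. Since $P_u\cN=\cN$, we have $\cN-P_U\cN\in S^{a+2,-1}$. The part of $F$ with $|z|\ge\rho$ contributes $S^{a+1-\eta}$ to the moments. So we can make $F$ orthogonal to $H_{g_t}$ by subtracting a section in $S^{a+2+\delta,-2}$ supported in the core. Solve $i\cJ\varphi=F$ by Lemma \ref{jacobi}(a), for each $t$. Then $\chi_0\varphi\in S^{a+2,0}$, and we add it to $\phi$. The time derivative and the terms supported in $|z|^2\ge|t|$ lie in $S^{a,0}$. The claim follows from Lemma \ref{structure}(c).

(O) Solve $\cS w=-F$ by Lemma \ref{outer}, with $w=\chi_0q_1+\phi_1$. Add $\pi_+q_1$ to $p$ and $\phi_1$ to $\phi$, and put $q=\pi_-q_1$. Then $W$ changes by $w-\chi_0q$, and Lemma \ref{structure}(a) applies. If $\cZ F=0$, replace $w$ by $w-\cZ w$ first.

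(G) Let $G_y$ and $\Upsilon$ be given by Lemma \ref{jacobi}(b) for the curve $h_{0,v}(\cdot-\alpha)$. By Lemma \ref{fixed} there is a $V_-$-valued $\gamma=\cO(\fw)$ with
\[
L\gamma+(c_0-1+\Upsilon)\gamma=q .
\]
Put $G=G_{\gamma(t)}(\xi)$, $G'=\gamma\log|\xi|^2+\Upsilon\gamma$ and $W'=4i\,\db W_\gamma$. The function $W'$ is radial and solves $\cS W'=0$ for $z\ne0$. Define
\begin{equation}\label{green}
\psi=\chi_0(G-\om G')+\om(W'+\chi_0q).
\end{equation}
The first term lies in $S^{a+4,-1}$ and the second in $S^{a+2,0}$. For $|z|^2\ge|t|/2$ the claim is then immediate from Lemma \ref{structure}(c).

For $|z|^2\le|t|$ write $\psi=G+\om\psi'$, with $\psi'=W'+q-G'$. Differentiating (\ref{expand}) and using the equation for $\gamma$, we get
\begin{equation}\label{rem}
\psi'\in S^{a,2}+S^{a+2+2\eta,0}\qquad\mbox{on the support of }\om .
\end{equation}
Since $\cS\psi'=\dot q-\p_tG'$, formula (\ref{compare}) shows that $\om\psi'$ contributes $\om(\dot q-\p_tG')+S^{a+2+2\eta,-2}$. The section $G$ is a Jacobi field up to the change in $p\in S^1$, so it contributes $\om\,\p_tG'+S^{a+3,-2}$. Finally $(1-\om)\dot q\in S^{a+4,-2}$.
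\end{proof}

\subsection{The first approximation}
The classes $S^{a,b}$ ignore logarithms. The estimate for $Q$ does not allow this, so in the first step we keep track of them.

\begin{proposition}\label{first}
There is a configuration $\bp^0$ with $\cN\in S^{2+\eta,-2}$ and the following properties:
\begin{gather}
v^0-e_0=\cO(\ell^{-1/2}),\quad \alpha^0=\cO(\ell^{-1/2}),\quad \dot b^0=\cO(\ell^{-2}),\quad L\dot\beta^0=\cO(\ell^{-2}),\label{par}\\
\cH\phi^0=\Lambda\dot\beta^0+S^{1/2},\label{Hphi}\\
\sigma^{-1}|\phi^0|+|\nabla\phi^0|\lesssim\ell^{-2}\langle\xi\rangle^{1/2}\qquad\mbox{for }|z|\le\rho .\label{sharp}
\end{gather}
Here $L$ and $\Lambda$ are taken with $m=0$.
\end{proposition}

\begin{proof}
{\bf Step 1}: \emph{The parameters.} We solve
\begin{equation}\label{mod}
L\dot b+d\fn(v)^*L\frac d{dt}\fn(b)+K(v)\dot b=0,\qquad v=b/\la,\quad b(0)=0,
\end{equation}
in the form $\dot b=\dot\la e_0+\gamma$, with the weight $\fw=\ell^{-5/2}$. For $\gamma=\cO(\fw)$ we have $v-e_0=\cO(\ell^{-1/2})$, and so $d\fn(v)=\cO(\ell^{-1/2})$. By homogeneity $d\fn(v)e_0=\fn(v)-d\fn(v)(v-e_0)=\cO(\ell^{-1})$. Hence
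\[
\frac d{dt}\fn(b)=\dot\la\,d\fn(v)e_0+d\fn(v)\gamma=\cO(\ell^{-3}),\qquad L\frac d{dt}\fn(b)=\cO(\ell^{-2}).
\]
By Lemma \ref{Lambda}, equation (\ref{mod}) reads $L\gamma+\cR(\gamma)=0$ with $\cR(\gamma)=\cO(\ell^{-2}\log\ell)$. For $j\ge1$, $D^jv$ involves only $[\gamma]_l$ with $l<j$. So the top derivative enters $D^j\cR$ only through $d\fn^*L(d\fn\,D^j\gamma)+KD^j\gamma$, which is $O(\fw[\gamma]_j)$ with a constant independent of $j$. Thus Lemma \ref{fixed} applies.

Equation (\ref{mod}) now gives $L\dot b=\cO(\ell^{-2})$. Define $c$ by $\dot c=\Theta(v)\dot b$ and $c(0)=0$. Since $\Theta(e_0)e_0=0$, we obtain (\ref{par}).

Take $p=0$ and $\phi=\om\phi_{\dot\beta}$. Then $W=W_{\dot\beta}$ outside the core. So $\cN\in S^{2,-2}$ by Lemma \ref{structure}(a), and the moments lie in $S^\eta$ by Lemma \ref{moments}.

\medskip
\noindent{\bf Step 2}: \emph{The inner correction.} Let
\[
\Phi=\frac i4\,\bar\xi\,\big(L\dot\beta-\dot\beta\log|\xi|^2+c_0\dot\beta\big),\qquad F=\la\p_tU-i\cJ_\xi(\om\Phi),
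\]
where $\cJ_\xi$ is the Jacobi operator in the variable $\xi$, and $\la\p_tU$ is defined for all $\xi$ by (\ref{Ut}). Outside the core,
\[
F=(\la\p_tU-\dot\beta/\xi)-4i\Gamma(g_t)(g_t',\db\Phi).
\]
The first term is holomorphic of order $-2$, so its angular mean vanishes. The second has order $-3+$. By (\ref{par}) all of these bounds carry a factor $\cO(\ell^{-2})$.

By (\ref{expand}), $\phi_{\dot\beta}=\la\Phi+\phi'$ with $\phi'\in S^{-2,3}+S^{2\eta,1}$. Moreover $\p_t(\la\Phi)+\cS\phi'=0$, because $i\Delta(\la\Phi)=\dot\beta/z$. Lemma \ref{structure}(b) and (\ref{compare}) therefore give
\[
\cN=\la^{-1}\chi_0F+S^{0,0}+S^{2+2\eta,-2}.
\]
In particular the inner products of $F$ with $H_{g_t}$ lie in $S^\eta$. We remove them by subtracting a section supported in the core, and solve $i\cJ_\xi\varphi=F$ by Lemma \ref{jacobi}(c). Then $\varphi$ has order $0+$, and $\cZ\varphi$ equals a constant $y(t)$ plus a term of order $-1+$, all with a factor $\cO(\ell^{-2})$. Add $\la\chi_0\varphi$ to $\phi$. As in (I), we now have $\cN\in S^{0,0}+S^{2+\eta,-2}$.

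\medskip
\noindent{\bf Step 3}: \emph{The logarithmic tail.} Apply (G) with $q=-\la y=\cO(|t|\ell^{-4})$. Afterward we still have $\cN=F_1+F_2$, with $F_1\in S^{0,0}$ and $F_2\in S^{2+\eta,-2}$. We may take $F_1$ to be $\CC^k$-valued. We claim that
\begin{equation}\label{ZF}
\cZ F_1\in S^{2+\eta,-2}.
\end{equation}
On the core this is clear. Outside the core, $\Gamma(0)=0$ and $u\in S^{2,-1}$ give $\Gamma(u)(\p u,\db u)\in S^{4,-3}$. Since $\beta\in V_+$, we have $\pi_-u\in S^{4,-2}$. The terms of (\ref{model}) containing $\kappa-1$, $A$ and $B$ map this class into $S^{4,-3}$. Hence $\cZ\cN=\cS\cZ u+S^{4,-3}$.

Now $\cZ U=0$, and (\ref{green}) gives $\cZ u=W'+S^{4,-1}$. Therefore $\cZ\cN\in S^{4,-3}$. So $\cZ F_1$ lies both in $S^{0,0}$ and in $S^{4,-3}+S^{2+\eta,-2}$. Since $\min(1,r^4\sigma^{-3})\le r^{8/3}\sigma^{-2}$, this proves (\ref{ZF}).

\medskip
\noindent{\bf Step 4}: \emph{The outer correction.} Apply (O) to $F_1-\cZ F_1$ with $a=1/2$. Here $q=0$, and the resulting configuration $\bp^0$ has $\cN\in S^{2+\eta,-2}$. Steps 2--4 have added to $\phi$ an element of $S^{2,0}+S^{1/2,1}$, which gives (\ref{Hphi}). On $|z|\le\rho$, formulas (\ref{expand}) and (\ref{rem}) show that
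\[
\phi^0=\la\om\Phi+\la\varphi+G+S^{2\eta,1}.
\]
Each of these terms satisfies (\ref{sharp}). For $G$ this is because its coefficient $\gamma$ is $O(|t|\ell^{-4})=O(\la\ell^{-2})$.
\end{proof}

\subsection{The iteration}

\begin{proposition}\label{step}
Suppose that $\bp$ differs from $\bp^0$ by a change of order $\delta$, and that $\cN\in S^{a'+2,-2}$ with $a'>\delta$. For every $a\in[\delta,a')$ there is a change of order $a$ after which $\cN\in S^{a+2+\delta,-2}$.
\end{proposition}

\begin{proof}
The statement becomes stronger as $a$ increases. So we may assume that $a$ and $a+\delta$ are not integers, and we may lose an arbitrarily small amount in $a$ during the proof.

We first remove the moments, which lie in $S^{a'}$. Let $\fw=|t|^{a/2}$. Add to $b$ a function $b_1$ with $b_1(0)=0$ and $\dot b_1=\gamma=\cO(\fw)$. Put $v_1=b_1/\la$ and $\beta_1=b_1+d\fn(v^0)b_1$. Then $\beta$ changes by $\beta_1+\beta_2$, with $\dot\beta_2\in S^{a+\delta}$. Add $\om(\phi_{\dot\beta_1}+\phi_{\dot\beta_2})$ to $\phi$, using the integers $m=[a/2]$ and $m=[(a+\delta)/2]$ respectively. Add also to $c$ a function $c_1\in S^{a+2}$.

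This is a change of order $a$. Outside the core it alters $W$ by a solution of $\cS W=0$. So $\cN\in S^{a+2,-2}$, by Lemma \ref{structure}(a). By Lemma \ref{moments} and (\ref{Hphi}), $\mu_V$ changes modulo $S^{a+\delta}$ by
\[
L\gamma+d\fn(v^0)^*L\frac d{dt}\big(d\fn(v^0)b_1\big)+\big(d^2\fn(v^0)v_1\big)^*L\dot\beta^0+K(v^0)\gamma+\big(dK(v^0)v_1\big)\dot b^0 ,
\]
where $L\dot\beta^0$ is the function in (\ref{par}). We have $v_1=\cO(\ell^2\fw)$ and $\frac d{dt}(d\fn(v^0)b_1)=\cO(\fw)$. So by (\ref{par}) and (\ref{Lbound}), every term after the first is $\cO(\ell^{1/2}\fw)$. The top derivative of $\gamma$ enters as in Step 1 above. Lemma \ref{fixed} thus provides $\gamma$ for which the new $\mu_V$ lies in $S^{a+\delta}$. We then choose $c_1$, by integrating from $t=0$, so that the new $\mu_c$ lies in $S^{a+\delta}$.

By (I) we can next arrange that $\cN=F_1+S^{a+2+\delta,-2}$, with $F_1\in S^{a,0}\subset S^{a+1,-1}$. We may take $F_1$ to be $\CC^k$-valued. Apply (O) to $F_1$, with $a+1$ in place of $a$. This leaves $\cN=-\cS(\chi_0q)+S^{a+2+\delta,-2}$, with $q\in S^{a+2}$. Finally apply (G) to $q$, with $a$ lowered slightly.
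\end{proof}

\begin{theorem}\label{approx}
In the setting of Theorem \ref{main} there is a smooth map $\tilde u:[-t_0,0)\times M\to N$, constant outside a fixed compact set, with these properties.
\begin{itemize}
\item[(i)] Each derivative of $\tilde u$ is bounded by a power of $1/|t|$.
\item[(ii)] $\p_t\tilde u-J\tau(\tilde u)$ and all its derivatives are $O(|t|^\infty)$.
\item[(iii)] $\|Q(\tilde u(t))\|_{L^\infty}\lesssim1/|t|$.
\end{itemize}
Moreover conclusions (1)--(3) of Theorem \ref{main} hold for $\tilde u$, with a map $u_*$ as described there.
\end{theorem}

\begin{proof}
Start from $\bp^0$, with $a'=\eta=2\delta$, and apply Proposition \ref{step} repeatedly with $a=a'-\delta/2$. The orders of the successive changes tend to infinity. We sum them asymptotically, multiplying the $j$-th change of $\phi$ by $\chi(r^2/\epsilon_j)$, and that of the parameters by $\chi(|t|/\epsilon_j)$, with $\epsilon_j\to0$ fast enough. Since $\cN$ has type $S^{0,-1}$, the resulting configuration has $\cN=O(r^\infty)$, together with all derivatives. It differs from $\bp^0$ by a change of order $\delta$, so it still satisfies (\ref{sharp}).

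We have $|Q(u)|\lesssim|\p u||\db u|$. For $|z|\ge\rho$, the bound $du\in S^{2,-2}$ gives $|du|\lesssim|t|^{-\eta-\e}$. For $|z|\le\rho$,
\[
|\p u|\lesssim\la^{-1}\langle\xi\rangle^{-2}+|t|^{-\e},\qquad |\db u|\lesssim\sigma^{-1}|\phi|+|\nabla\phi|\lesssim\min\big(\ell^{-2}\langle\xi\rangle^{1/2},|t|^{-\e}\big).
\]
Since $\la^{-1}\ell^{-2}=1/|t|$, we conclude that $|Q(u)|\lesssim1/|t|$ everywhere.

Fix a small $r_1$. Let $\hat u$ be equal to $\chi(|z|^2/r_1^2)u$ near $\Sigma$, the product being taken in the chart, and to $u^\circ$ elsewhere. Put $u_*=\hat u(0)$. From $\phi\in S^{0,1}$ we get $|u_*|\lesssim|z|^{1-\e}$ and $|du_*|\lesssim|z|^{-\e}$ near $\Sigma$. So $\|u_*-u^\circ\|_{H^1}<\epsilon$ if $r_1$ is small.

The error $\p_t\hat u-J\tau(\hat u)$ is smooth on $[-t_0,0]\times M$, compactly supported, and flat along $\{0\}\times\Sigma$. All derivatives of $\hat u$ are bounded by powers of $1/r$. So these three properties persist if $\hat u$ is replaced by $\Pi(\hat u+\psi)$, where $\psi$ has the same three properties and vanishes at $t=0$. If the error is $t^j\mathsf e(x)+O(t^{j+1})$, then $\mathsf e$ is tangent to $N$ along $u_*$, and adding $-t^{j+1}\mathsf e/(j+1)$ to $\psi$ makes the error $O(t^{j+1})$. By Borel's lemma there is a single $\psi$ for which $\tilde u=\Pi(\hat u+\psi)$ satisfies (ii). Properties (i) and (iii) are unaffected.

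Finally, $\tilde u$ is smooth up to $t=0$ away from $\Sigma$. Near $\Sigma$ we have $\tilde u-U\in S^{0,1}$ and $g_t\to f$. This gives (1)--(3).
\end{proof}

\section{Energy estimates}

We use the local theory in the following form \cite{DW,D,McG,KLPST}. A map which lies in $H^s(M,N)$ for all $s$ is the initial value of a unique smooth solution of (\ref{flow}), in both directions of time. The time of existence is controlled by one fixed Sobolev norm, and on that time interval every higher norm is bounded in terms of the data.

In this section $\langle\cdot,\cdot\rangle$ is the Riemannian metric, $R$ is the curvature of $N$, and $\Delta$ is the covariant Laplacian on $u^{-1}TN$.

\begin{lemma}\label{curv}
For every section $X$ of $u^{-1}TN$,
\[
\Big|\sum_j\langle R(JX,\p_ju)\p_ju,X\rangle\Big|\lesssim|Q(u)|\,|X|^2 .
\]
\end{lemma}

\begin{proof}
Let $\mathsf q(Y)=\langle R(JX,Y)Y,X\rangle$. By the K\"ahler symmetries of $R$,
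\[
\mathsf q(JY)=\langle R(X,Y)JY,X\rangle=-\langle R(X,Y)Y,JX\rangle=-\mathsf q(Y).
\]
A real quadratic form with this property is the real part of a complex quadratic form. Hence $\sum_j\mathsf q(\p_ju)$ is a real linear function of the tensor (\ref{Q}).
\end{proof}

\begin{theorem}\label{glue}
Let $\tilde u$ be constant outside a fixed compact set and satisfy (i)--(iii) of Theorem \ref{approx}. Then (\ref{flow}) has a smooth solution $u$ on some interval $[-T,0)$, with $\|u(t)-\tilde u(t)\|_{H^s}=O(|t|^\infty)$ for every $s$.
\end{theorem}

\begin{proof}
Let $t_\nu\uparrow0$, and let $u$ solve (\ref{flow}) backward in time from $u(t_\nu)=\tilde u(t_\nu)$. Fix a large integer $s>n/2+2$. The letter $m$ denotes large exponents which, like all constants below, do not depend on $\nu$. We work on an interval ending at $t_\nu$ on which
\[
Z(t):=\|u-\tilde u\|_{H^{2s}}\le|t|^{m_0},
\]
with $m_0$ so large that $\|Q(u)\|_{L^\infty}\lesssim1/|t|$ there.

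\medskip
\noindent{\bf The $L^2$ norm.} Write $u=\exp_{\tilde u}\psi$, and let $X_0=\|\psi\|_{L^2}$. Expanding the equation about $\tilde u$ gives
\[
\nabla_t\psi=J\Big(\Delta\psi+\sum_jR(\psi,\p_j\tilde u)\p_j\tilde u\Big)+F,\qquad \|F\|_{L^2}\lesssim|t|^{-m}Z^2+|t|^\infty .
\]
The operator $J\Delta$ is skew-adjoint. So Lemma \ref{curv} gives
\begin{equation}\label{low}
|\dot X_0|\lesssim|t|^{-1}X_0+|t|^{-m}Z^2+|t|^\infty .
\end{equation}

\medskip
\noindent{\bf The top norm.} Let $\tau_s(u)=\Delta^{s-1}\tau(u)$, and put
\[
\mathcal A_uX=J\Delta X+\sum_jR(JX,\p_ju)\p_ju .
\]
For any time dependent map we have $\nabla_t\tau(u)=\Delta\p_tu+\sum_jR(\p_tu,\p_ju)\p_ju$. The commutator $[\nabla_t,\Delta]$ has order one, and its coefficients contain at most one derivative of $\p_tu$ and two of $u$. Hence a solution satisfies
\begin{equation}\label{taus}
(\nabla_t-\mathcal A_u)\tau_s(u)=\mathcal E(u).
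\end{equation}
Here $\mathcal E(u)$ is a sum of products of derivatives of $u$, with smooth coefficients. Each factor has order at most $2s-1$, and the total order is at most $2s+2$. In each product at most one factor has order greater than $s+1$. So by Sobolev embedding
\[
\|\mathcal E(u)-\mathcal E(\tilde u)\|_{L^2}\lesssim|t|^{-m}\|u-\tilde u\|_{H^{2s-1}} .
\]
The map $\tilde u$ satisfies (\ref{taus}) up to $O(|t|^\infty)$.

Let $X=\tau_s(u)-P_u\tau_s(\tilde u)$, and $X_1=\|X\|_{L^2}$. The expression $(\nabla_t-\mathcal A_u)P_u\tau_s(\tilde u)$ is a smooth function of $\p_tu$ and of the derivatives of $u$ up to order two. It equals $(\nabla_t-\mathcal A_{\tilde u})\tau_s(\tilde u)$ when $u=\tilde u$. Therefore
\[
\|(\nabla_t-\mathcal A_u)X\|_{L^2}\lesssim|t|^{-m}\|u-\tilde u\|_{H^{2s-1}}+|t|^\infty .
\]
In the ambient space $\tau_s(u)$ is the $s$-th power of the Laplacian applied to $u$, plus terms of order at most $2s-1$. Hence
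\[
Z\lesssim X_1+|t|^{-m}\|u-\tilde u\|_{H^{2s-1}} .
\]
We interpolate $H^{2s-1}$ between $L^2$ and $H^{2s}$ in the last two inequalities, and use Lemma \ref{curv}. With a larger $m$, this gives
\begin{equation}\label{high}
Z\lesssim X_1+|t|^{-m}X_0,\qquad |\dot X_1|\lesssim|t|^{-1}X_1+|t|^{-m}X_0+|t|^\infty .
\end{equation}

\medskip
\noindent{\bf Conclusion.} Put $\mathsf E=X_0+|t|^mX_1$. By (\ref{low}) and (\ref{high}) we have $Z\lesssim|t|^{-m}\mathsf E$ and
\[
|\dot{\mathsf E}|\le C|t|^{-1}\mathsf E+C|t|^{-3m}\mathsf E^2+O(|t|^\infty),\qquad \mathsf E(t_\nu)=0 .
\]
As long as $C\,\mathsf E\le|t|^{3m}$, Gronwall's inequality gives, for every $j$,
\[
\mathsf E(t)\lesssim|t|^{C+1}\int_0^{|t|}x^{j-C-1}dx .
\]
Thus $\mathsf E=O(|t|^\infty)$, uniformly in $\nu$. A continuity argument now shows that $u$ exists on $[-T_s,t_\nu]$ and satisfies $Z=O(|t|^\infty)$ there, with $T_s$ independent of $\nu$.

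Fix one value of $s$ for which $H^{2s}$ controls the time of existence, and let $T=T_s$. For larger $s$, the local theory propagates the $H^{2s}$ bound from $-T_s$ back to $-T$. A subsequence of the solutions therefore converges, locally smoothly on $[-T,0)\times M$, to a solution with the required bounds.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}.}
Apply Theorem \ref{glue} to the map $\tilde u$ of Theorem \ref{approx}. Since $u-\tilde u=O(|t|^\infty)$ in every $H^s$, conclusions (1)--(3) pass from $\tilde u$ to $u$.\qed

\medskip
\noindent{\bf Proof of Corollary \ref{cor}.}
For $n=2$ take $u^\circ$ constant. The conserved energy of the solution is $E(u_*)+E(f)$, and $E(u_*)\lesssim\epsilon^2$.

For $n\ge3$, modify the given map inside a flat ball of radius $4R_0$ so that it equals $f(\infty)$ on the concentric ball of radius $2R_0$. This can be done at a cost $O(R_0^{n-2})$ in the square of the $H^1$ norm. Call the result $u^\circ$. By Theorem \ref{main},
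\[
\limsup_{t\uparrow0}\|u(t)-u^\circ\|_{H^1}^2\lesssim\epsilon^2+R_0^{n-2},
\]
and we take $u(t)$, with $t$ close to $0$, as initial data.\qed

\appendix
\section{Proof of Proposition \ref{exist}}

(1) A uniruled projective manifold contains a rational curve with
\[
f^*TN\cong\cO(2)\oplus\cO(1)^d\oplus\cO^{k-1-d};
\]
see \cite[IV.2.9]{Ko} and \cite{H}. Then $H^1(f^*TN)=0$, so $f$ is nondegenerate. Nearby curves are immersed. Their normal bundles are small deformations of $\cO(1)^d\oplus\cO^{k-1-d}$, which is rigid. So the splitting type is constant.

(2) Here $f^*TN$ is the direct sum of $\cO(2)$ and the normal bundle. The space $H^0(f^*TN)$ has dimension three and is tangent to the reparametrizations of $f$. Hence these are the only nearby holomorphic maps, and $f$ is regular.

(3) By semicontinuity there is a curve $g$ near the given one, with the same area, around which the splitting type is constant. Evaluation at $0$ and $\infty$ then has constant rank near $g$. Its fiber through $g$ has dimension $h^0(g^*TN\otimes\cO(-2))$. If this dimension were at least two, Mori's bend and break lemma \cite[Proposition 3.2]{De} would deform $g$ into a reducible or nonreduced sum of rational curves. One of these would have smaller area, which is impossible. So the dimension is one. This means that $d_1=2$ and $d_j\le1$ for $j\ge2$.\qed

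\begin{thebibliography}{99}

\bibitem{BIKT1} I. Bejenaru, A. Ionescu, C. Kenig and D. Tataru, \emph{Global Schr\"odinger maps in dimensions $d\ge2$: small data in the critical Sobolev spaces}, Ann. of Math. {\bf 173} (2011), 1443--1506.

\bibitem{BIKT2} I. Bejenaru, A. Ionescu, C. Kenig and D. Tataru, \emph{Equivariant Schr\"odinger maps in two spatial dimensions}, Duke Math. J. {\bf 162} (2013), 1967--2025.

\bibitem{DPPW} J. D\'avila, M. del Pino, C. Pesce and J. Wei, \emph{Blow-up for the 3-dimensional axially symmetric harmonic map flow into $S^2$}, arXiv:1902.03995.

\bibitem{DPW} J. D\'avila, M. del Pino and J. Wei, \emph{Singularity formation for the two-dimensional harmonic map flow into $S^2$}, Invent. Math. {\bf 219} (2020), 345--466.

\bibitem{De} O. Debarre, \emph{Higher-dimensional algebraic geometry}, Springer, 2001.

\bibitem{D} W. Ding, \emph{On the Schr\"odinger flows}, Proceedings of the ICM (Beijing, 2002), Vol. II, 283--291.

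\bibitem{DW} W. Ding and Y. Wang, \emph{Local Schr\"odinger flow into K\"ahler manifolds}, Sci. China Ser. A {\bf 44} (2001), 1446--1464.

\bibitem{H} J.-M. Hwang, \emph{Mori geometry meets Cartan geometry: varieties of minimal rational tangents}, arXiv:1501.04720.

\bibitem{JXYZ} J. Jendrej, J. Xu, X. Yuan and L. Zhao, \emph{Quantized slow blowup dynamics for the energy-critical Schr\"odinger map flow}, arXiv:2610.20313.

\bibitem{Ka} I. Kadar, \emph{Construction of multi-soliton solutions for the energy critical wave equation in dimension 3}, arXiv:2409.05267.

\bibitem{KLPST} C. Kenig, T. Lamm, D. Pollack, G. Staffilani and T. Toro, \emph{The Cauchy problem for Schr\"odinger flows into K\"ahler manifolds}, arXiv:0911.3141.

\bibitem{Ko} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{KST} J. Krieger, W. Schlag and D. Tataru, \emph{Renormalization and blow up for charge one equivariant critical wave maps}, Invent. Math. {\bf 171} (2008), 543--615.

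\bibitem{Li} Z. Li, \emph{Global Schr\"odinger map flows to K\"ahler manifolds with small data in critical Sobolev spaces}, arXiv:1811.10924 and arXiv:1903.05551.

\bibitem{McG} H. McGahagan, \emph{An approximation scheme for Schr\"odinger maps}, Comm. Partial Differential Equations {\bf 32} (2007), 375--400.

\bibitem{M} F. Merle, \emph{Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity}, Comm. Math. Phys. {\bf 129} (1990), 223--240.

\bibitem{MRR} F. Merle, P. Rapha\"el and I. Rodnianski, \emph{Blowup dynamics for smooth data equivariant solutions to the critical Schr\"odinger map problem}, Invent. Math. {\bf 193} (2013), 249--365.

\bibitem{P} G. Perelman, \emph{Blow up dynamics for equivariant critical Schr\"odinger maps}, Comm. Math. Phys. {\bf 330} (2014), 69--105.

\bibitem{R} P. Rapha\"el, \emph{Existence and stability of a solution blowing up on a sphere for an $L^2$-supercritical nonlinear Schr\"odinger equation}, Duke Math. J. {\bf 134} (2006), 199--258.

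\bibitem{RRS} I. Rodnianski, Y. Rubinstein and G. Staffilani, \emph{On the global well-posedness of the one-dimensional Schr\"odinger map flow}, Anal. PDE {\bf 2} (2009), 187--209.

\bibitem{SWZ} F. Shao, D. Wei and Z. Zhang, \emph{On blow-up for the supercritical defocusing nonlinear wave equation}, arXiv:2405.19674.

\bibitem{WZ} S. Wang and Y. Zhou, \emph{Periodic Schr\"odinger map flow on K\"ahler manifolds}, arXiv:2302.09969.

\bibitem{WZZ} J. Wei, Q. Zhang and Y. Zhou, \emph{Finite-time singularity formations for the Landau-Lifshitz-Gilbert equation in dimension two}, preprint.

\end{thebibliography}

\end{document}
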